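# The growth of automorphic orbits and a prime number theorem for free groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the exponential growth rate of every $\operatorname{Aut}(F_r)$-orbit of elements and of conjugacy classes in the free group $F_r$. This solves a problem of Puder and Wu. In particular, it proves their conjecture that every nontrivial non-primitive orbit of elements has growth rate $\sqrt{2r-1}$. The method also gives the growth rate of the set of automorphisms, and of the conjugacy classes of values of any word. Finally, we find the exact asymptotic number of non-prime endomorphisms of $F_r$. For $r=2$ this proves Thom's conjecture. At $r=5$ the dominant source of non-primes changes.

## 1. Introduction

Let $F$ be free with basis $a_1,\dots,a_r$, where $r\ge2$, and put
$$q=2r-1,\qquad p=2r-3.$$
We write $|g|$ for word length, $\|g\|$ for cyclically reduced length, and $B_n$ for the ball of radius $n$.

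Thom [Th] proposed counting the primes of the monoid $\operatorname{End}(F)$, ordered by the lengths of the images of the generators. We count its primes, its units, and the orbits of its units on $F$. The last problem is the hardest, and its solution is our main result.

### Orbits

Puder and Wu [PW] answered a question of Wicks by showing that primitive conjugacy classes have growth rate $2r-3$. The same holds for primitive elements when $r\ge3$. They asked about all other orbits and proposed two answers. Let $\mu(w)$ be the least positive number of occurrences of a letter, counted together with its inverse, in an automorphic image of $w\neq1$.

* *Strong conjecture:* the orbit of the conjugacy class of $w$ has growth rate $(2r-3)^{1/\mu(w)}$.
* *Weak conjecture:* if $w$ is not primitive, the orbit of the element $w$ has growth rate $\sqrt{2r-1}$.

In rank two the problem reduces to counting curves on a punctured torus; see [ES]. In general, Puder [Pu2, Theorem 8.2] showed that the words of primitivity rank $k$ have growth rate $\max(\sqrt q,2k-1)$. This gives the weak conjecture when $2k-1\le\sqrt q$, but gives no information in the generic case $k=r$. The recent preprint [NLB] proves new lower bounds and leaves the weak conjecture open.

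Our answer is expressed in terms of one-edge free splittings. A *splitting* $S$ of $F$ is of one of two kinds.

* *Nonseparating:* $F=A*\langle t\rangle$, with $t$ specified. Let $\ell_S(w)$ be the number of occurrences of $t^{\pm1}$ in the cyclically reduced normal form of $w$.
* *Separating:* $F=A*A'$, with $\operatorname{rk}A\ge\operatorname{rk}A'\ge1$. Let $\ell_S(w)$ be the number of syllables in the cyclically reduced normal form of $w$, or $0$ if $w$ is conjugate into a factor.

In both cases $\ell_S$ is translation length in the Bass–Serre tree, and we put $\rho(S)=\operatorname{rk}A$. For a tuple $\mathbf w=(w_1,\dots,w_m)$ of nontrivial conjugacy classes, define $\|\mathbf w\|$ and $\ell_S(\mathbf w)$ by summing over the entries. Set
$$h(\mathbf w)=\max_{S:\ \ell_S(\mathbf w)>0}\ \frac{\log(2\rho(S)-1)}{\ell_S(\mathbf w)}.$$
The maximum exists because the numerator takes finitely many values and the denominator is a positive integer. It is invariant under $\operatorname{Aut}(F)$.

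**Theorem A.** *Let $N_{\mathbf w}(n)$ be the number of tuples $\mathbf v$ in the $\operatorname{Aut}(F)$-orbit of $\mathbf w$ with $\|\mathbf v\|\le n$. Then*
$$N_{\mathbf w}(n)=\exp\bigl(h(\mathbf w)\,n+O(\sqrt n\log n)\bigr).$$

**Corollary B.** *If $w\in F$ is neither trivial nor primitive, then*
$$|\operatorname{Aut}(F)w\cap B_n|\asymp(2r-1)^{n/2}.$$

So the weak conjecture holds, with the exact order of magnitude. The strong conjecture holds for $w$ exactly when a nonseparating splitting attains the maximum, which is not always the case (Remark 5.1). The lower bound in Theorem A is elementary, and we claim no novelty for it or for that remark. What is new is the matching upper bound for every orbit.

### Primes

Following [Th], an endomorphism is *prime* if it is injective and, in every factorization $\alpha\circ\beta$, one factor is an automorphism. Let $P_r(n)$ be the proportion of tuples $(u_1,\dots,u_r)\in B_n^r$ for which $a_i\mapsto u_i$ is not prime. For $r=2$, Thom proved that the logarithmic density $\delta_{\rm np}$ of non-primes lies in $[3/4,27/28]$. He conjectured that it equals $3/4$.

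**Theorem C.** *As $n\to\infty$,*
$$P_r(n)\sim\begin{cases}\dfrac{r-1}{2}\,n\,q^{-\lceil n/2\rceil}&\text{if } r=2,3,4,\\[2mm] C_r\,(p/q)^{(r-1)n}&\text{if } r\ge5,\end{cases}$$
*where*
$$C_r=r^2\left(\frac{(r-1)^2}{r(r-2)}\right)^{r-1}\left(1+\frac{2}{p^{2r-2}-q}\right).$$
*For $r\le4$, in almost every non-prime tuple some $u_i$ is a square. For $r\ge5$, in almost every non-prime tuple some $r-1$ of the $u_i$ omit a common letter after a simultaneous conjugation.*

In rank two the number of non-primes is therefore asymptotic to $2n\,3^{n+\lfloor n/2\rfloor}$, and $\delta_{\rm np}=3/4$.

### Units and word values

**Theorem D.** *The number of automorphisms $\phi$ of $F$ with $|\phi(a_i)|\le n$ for all $i$ is $\beta_r^{\,n}\exp(O(\sqrt n\log n))$, where*
$$\beta_r=\sqrt3\cdot1\cdot3\cdot5\cdots(2r-3).$$

Let $w\ne1$ be an element of a free group $F_d$. Consider all images of $w$ under homomorphisms to free groups with chosen bases. Let $\nu(w)$ be the least positive number of occurrences of a letter, together with its inverse, in the cyclic reduction of such an image.

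**Theorem E.** *The number of conjugacy classes of length at most $n$ in $F$ that consist of values of $w$ is $q^{\,n/\nu(w)+O(\log n)}$.*

For the commutator word, Park [Pa] found precise asymptotics.

### Method

Theorem A rests on two independent facts. Section 3 bounds the number of ways to label a graph so that it folds onto a rose by a homotopy equivalence. Up to a subexponential factor, the only freedom lies in winding arcs around small subgraphs. Section 4 shows that the cancellation pattern of $\phi(w)$ has a description of size $O(\log\|\phi(w)\|)$, however long the words $\phi(a_i)$ are.

Implied constants depend only on $r$ and the fixed words.

## 2. Graphs

Graphs are finite, and edges are counted without orientation. A *labelling* assigns letters $a_i^{\pm1}$ to oriented edges, with opposite orientations receiving inverse letters. Equivalently, it is a map to the rose $R$ with $\pi_1R=F$. A *fold* identifies two edges that leave the same vertex with the same label. A labelled graph that admits no fold is *immersed*.

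We use the following standard facts [St]. A fold is surjective on $\pi_1$. It is a homotopy equivalence exactly when the two terminal vertices are distinct. A locally injective map of connected graphs that is surjective on $\pi_1$ is an embedding.

The *Stallings graph* of a finitely generated subgroup $K\le F$ is the immersed, connected, based graph that represents $K$ and has no vertex of degree one except possibly the base vertex. For $K\ne1$ it consists of a *core*, with all degrees at least two, and a possibly trivial *stem* leading to the base vertex.

In a connected graph of rank $k$ we have $\sum_x(\deg x-2)=2k-2$. This has two consequences.

**(G1)** Consider a connected based graph of rank at most $r$ in which only the base vertex may have degree one. Call the base vertex and the vertices of degree at least three *nodes*. The degrees of the nodes sum to at most $6r$, so the nodes cut the graph into at most $3r$ *arcs*. In particular there are $n^{O(1)}$ such graphs with at most $n$ edges.

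**(G2)** In a connected graph of rank $k\ge1$, there are at most $2(2k-1)^t$ reduced paths of length $t$ with given endpoints. Indeed, the graph is a core with trees attached, and degrees in the core are at most $2k$. The path is determined by its part in the core, whose initial vertex and length are prescribed.

## 3. Counting homotopy equivalences

Let $\Gamma$ be a connected based graph. Call a labelling $f:\Gamma\to R$ *admissible* if:

* $f$ is a homotopy equivalence onto its image, and
* at every vertex other than the base vertex, there are two outgoing edges with different labels.

Folds preserve admissibility. Every fold of an admissibly labelled graph is a homotopy equivalence, because $f$ is injective on $\pi_1$. Such a graph is immersed exactly when it has one vertex.

An *absorption sequence* for $f$ consists of maps $\Gamma\to\Gamma_1\to\dots\to\Gamma_s$, each a composition of zero or more folds, together with edges $e_i\subset\Gamma_i$ and connected subgraphs $Z_i\subset\Gamma_i$ of ranks $k_i\ge1$. Let $E_i$ be the set of edges of $\Gamma$ that map to $e_i$. We require:

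**(a)** the sets $E_i$ are pairwise disjoint;

**(b)** if $j\ge i$, no edge of $E_j$ maps into $Z_i$.

The *cost* of the sequence is $\sum_i\log(2k_i-1)$. Let $c(f)$ be the largest cost of an absorption sequence for $f$. The empty sequence is allowed.

**Proposition 3.1.** *If $\Gamma$ has at most $n$ edges, where $n\ge2$, then*
$$\sum_{f\ \mathrm{admissible}}e^{-c(f)}\le\exp(O(\sqrt n\log n)).$$
*Hence at most $\exp(c+O(\sqrt n\log n))$ admissible labellings satisfy $c(f)\le c$.*

**Proof.** Put $L=\lceil\sqrt n\,\rceil$. For each $f$ we fold $\Gamma$ to a rose in stages, and record the process without its labels.

A *state* is an unlabelled quotient map $\Gamma\to\Delta$, together with a subgraph $Z\subset\Delta$ all of whose components have positive rank. Throughout the process, $Z$ is immersed for the labelling induced by $f$. We start with $\Delta=\Gamma$ and $Z=\varnothing$. We stop when $\Delta$ has one vertex. The final state determines $f$ up to at most $(2r)^r$ choices.

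Given a state that is not final, let $D$ be the union of the edges having an endpoint at distance less than $L$ from a node. By (G1), $D$ has at most $6rL$ edges. Put $U=Z\cup D$. Call the state *regular* if each component of $U$ of positive rank contains a component of $Z$ of the same rank. Each component of $U$ is then either a tree, or a single component of $Z$ with trees attached. Otherwise call the state *exceptional*.

*Exceptional steps.* Let $U^*$ be the union of the components of $U$ of positive rank. Perform folds within $U^*$ until its image is immersed. Take this image as the new $Z$.

Consider the sum of $2\operatorname{rk}Z_0-1$ over the components $Z_0$ of $Z$. It lies between $0$ and $2r$, and it strictly increases in an exceptional step. To see this, suppose that a component of $U^*$ of rank $k$ contains components of $Z$ of ranks $l_1,\dots,l_j$. Then $\sum l_i\le k$. So $\sum(2l_i-1)\le2k-1$, with equality only if $j=1$ and $l_1=k$. Folding $U^*$ preserves its components and their ranks.

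There are therefore at most $2r$ exceptional steps. Regular steps will leave $Z$ unchanged, so $Z$ always has $O(L)$ edges. An exceptional step thus consists of $O(L)$ folds, each specified by a pair of oriented edges. As $f$ varies, it has at most $\exp(O(L\log n))$ outcomes from a given state. We assign it cost zero.

*Regular steps.* Perform any $L$ successive folds, stopping earlier if the graph becomes immersed.

We claim that all these folds take place in the image of $D$. We show by induction that, after $j$ folds, every vertex of $\Delta$ that has been identified with another lies within distance $j$ of a node. Suppose the next fold occurs at a vertex $x$. If $x$ has only one preimage in $\Delta$, that preimage is a node, since any other vertex has exactly two outgoing edges and their labels differ. In all cases, then, the preimages of $x$ lie within distance $j<L$ of a node. So the folded edges come from $D$, and the newly identified vertices lie within distance $j+1$ of a node. This proves the claim.

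Let $U'$ be the image of $U$. The map $U\to U'$ is a composition of folds and a homotopy equivalence. A component $Z_0$ of $Z$ maps to its component of $U'$ locally injectively, and surjectively on $\pi_1$. Hence $Z_0$ embeds, and that component of $U'$ is $Z_0$ with trees attached. The other components of $U'$ are trees. We keep the embedded copy of $Z$ as the new $Z$.

Call an edge of $\Delta$ *absorbed* in this step if it is not in $Z$ but maps into $Z$. Charge it $\log(2k-1)$, where $k$ is the rank of the component of $Z$ into which it maps. The *cost of the step* is the sum of these charges. It depends only on the old and new states. We claim that, for a fixed regular state,
$$\sum_{\text{possible next states}}e^{-\text{cost of the step}}\le n^{O(1)}.\tag{1}$$

The next state is determined by the unlabelled map $U\to U'$. Each component of $Z$ contains a cycle, and hence a node. So in any arc of $\Delta$, the edges outside $Z$ are consecutive. The edges outside $D$ are also consecutive. Therefore the edges of $U$ outside $Z$ form at most $6r$ segments, each contained in an arc. Each segment spells a reduced word, so it maps to a reduced path in $U'$. We specify $U\to U'$ by three choices.

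1. *The graph $U'\supset Z$.* Each leaf outside $Z$ is the image of an endpoint of a segment, so there are at most $12r$ such leaves. Thus $U'$ is built from $Z$ by adding $O(r)$ isolated vertices and pendant paths, each of length at most $n$. There are $n^{O(1)}$ choices.

2. *For each segment, the images of its endpoints, and whether its image contains an edge of $Z$.* There are $n^{O(1)}$ choices. If the image contains no edge of $Z$, it is now determined. Otherwise it runs through a tree to a component $Z_0$, then inside $Z_0$, and then out through a tree. The two outer parts are determined. So are the endpoints and the length $t$ of the middle part.

3. *The middle parts.* By (G2), each has at most $2(2k-1)^t$ possibilities, where $k=\operatorname{rk}Z_0$. Its $t$ absorbed edges contribute exactly $t\log(2k-1)$ to the cost.

Given the first two choices, the sum of $e^{-\text{cost}}$ over the third is at most $2^{6r}$. This proves (1).

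*Summation.* Each fold removes an edge, so there are at most $n/L+1$ regular steps. The sequences of states arising from all $f$ form a rooted tree. Summing over this tree from the leaves to the root gives
$$\sum_f e^{-\text{total cost of the steps for }f}\le(2r)^r\,\bigl(n^{O(1)}\bigr)^{n/L+1}\,\bigl(e^{O(L\log n)}\bigr)^{2r}=e^{O(\sqrt n\log n)}.$$

It remains to see that the total cost is at most $c(f)$. List the absorbed edges $e_i$ chronologically, in any order within a step. Let $\Gamma_i$ be the graph at the start of the step that absorbs $e_i$, and let $Z_i$ be the component that absorbs it. An absorbed edge lies outside $Z$ before its step and inside $Z$ afterwards. Every step maps the old $Z$ into the new one. These two facts give (a) and (b), so we have an absorption sequence with the same total cost. ∎

## 4. Cancellation has a short description

Let $W$ be a word, not necessarily reduced, with positions $1,\dots,N$. A *pairing* is a bijection between two intervals of positions, of one of two types:

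* a translation $x\mapsto x+c$ that matches equal letters;
* a reflection $x\mapsto c-x$ that matches inverse letters.

A reflection pairing has no fixed position. Inverses, restrictions to intervals, and compositions of pairings are pairings.

The next proof uses the transmission move from Makanin's algorithm and the Rips machine, in the discrete form of Agol, Hass and Thurston [AHT].

**Lemma 4.1.** *Suppose an equivalence relation on the positions of $W$ is generated by $k$ pairings. Then its restriction to any prefix of $W$ is generated by at most $k$ pairings of that prefix.*

**Proof.** It suffices to remove the last position $N$. Discard identity pairings. If a reflection has $N$ in both its domain and its range, these two intervals coincide. We may then restrict it to the upper half of the interval without changing the relation. A nontrivial translation cannot have $N$ in both. After inverting some pairings, we may therefore assume that no range contains $N$.

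If no domain contains $N$, we are done. Otherwise, let $g$ have the longest domain among the pairings whose domain contains $N$. Every other such pairing $f$ has $\operatorname{dom}f\subset\operatorname{dom}g$. Replace it by $f\circ g^{-1}$, defined on $g(\operatorname{dom}f)$. The relation is unchanged, and $N$ now occurs only in the pair $(N,g(N))$. Deleting this pair does not affect the relation on $1,\dots,N-1$. ∎

Fix cyclically reduced words $w_1,\dots,w_m$ in $F_d=F(x_1,\dots,x_d)$, of total length $b$. Let $\phi:F_d\to F$ be a homomorphism with all $\phi(w_j)\ne1$ and $\sum_j\|\phi(w_j)\|\le n$. Let $\Sigma$ be the disjoint union of $m$ cycles spelling the cyclic reductions $v_j$ of the $\phi(w_j)$. Let $X_0$ be a wedge of loops spelling the nontrivial reduced words $\phi(x_i)$.

**Lemma 4.2.** *There are a graph $X$ obtained from $X_0$ by folds, and label-preserving maps $\Sigma\to Q\to X$, with the following properties.*

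1. *The map $\Sigma\to Q$ is onto, and $Q\to X$ is injective on edges.*
2. *The $j$-th cycle of $\Sigma$ represents the conjugacy class of the image of $w_j$ under $F_d\to\pi_1X_0\to\pi_1X$.*
3. *As $\phi$ varies, the unlabelled map $\Sigma\to Q$ has only $n^{O(1)}$ isomorphism types.*

**Proof.** Write $\phi(w_j)$ as a cyclic sequence of nonempty blocks $\phi(x_i)^{\pm1}$. Choose a junction where cancellation is possible, and cancel as far as possible within the two adjacent blocks. If only one block remains, cyclically reduce it. Either the junction becomes reduced, or a block disappears and the junction merges with a neighbouring one.

Give weight two to each unreduced junction and weight one to each reduced junction. Each operation decreases the total weight. So after at most $2b$ operations in all, we reach the words $v_j$. Together they consist of at most $b$ surviving blocks. Start each $v_j$ at the beginning of a block.

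Whenever two letters cancel, fold the corresponding edges in the current quotient of $X_0$, unless they already coincide. Call the resulting graph $X$. The surviving letters give a map $\Sigma\to X$ satisfying (2).

Now form the concatenation
$$W=v_1\cdots v_m\,\phi(x_1)\cdots\phi(x_d),$$
without reducing it. Each cancellation operation gives a pairing in the part $\phi(x_1)\cdots\phi(x_d)$. The equivalence classes generated by these pairings are the edges of $X$. Add one pairing for each surviving block, matching its place in $v_j$ with its place in $\phi(x_i)$. Two positions of $v_1\cdots v_m$ are then equivalent exactly when they map to the same edge of $X$.

Let $Q$ be obtained from $\Sigma$ by gluing equivalent edges, together with their endpoints, in the orientation dictated by the labels. This gives (1). By Lemma 4.1, the gluing is generated by at most $3b$ pairings of a word of length at most $n$. Translations preserve orientation and reflections reverse it. So these pairings and the lengths of the $v_j$ determine the unlabelled map $\Sigma\to Q$. There are $O(n^3)$ choices for each pairing, which gives (3). ∎

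The $v_j$ are cyclically reduced. Hence every vertex of every labelled quotient of $\Sigma$ has two outgoing edges with different labels.

The next lemma is close to the free factor criterion of [Pu1]. We give a direct proof.

**Lemma 4.3.** *If $\phi$ is an automorphism of $F$, one can identify at most $r-1$ pairs of vertices of $Q$ to obtain a connected graph $\Gamma$ whose labelling is admissible for any base vertex.*

**Proof.** The map $X_0\to R$ is a homotopy equivalence. So $X$ folds onto $R$, and each fold identifies one pair of edges and one pair of distinct vertices.

Follow the image of $\Sigma$ through these folds. If both folded edges belong to the image, it undergoes a fold that preserves its Euler characteristic. Otherwise it is unchanged, or two of its vertices are identified. The map from $Q$ onto its image in $X$ also only identifies vertices.

Thus $Q$ maps onto a subrose $R'$ by a sequence of folds preserving $\chi$ and $s$ identifications of two distinct vertices. All degrees in $Q$ are at least two, so $\chi(Q)\le0$. Hence $s=\chi(Q)-\chi(R')\le r-1$.

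Lift these $s$ pairs of vertices to $Q$ and identify them first. The resulting graph $\Gamma$ folds onto $R'$, so it is connected and $\pi_1\Gamma\to\pi_1R'$ is onto. Also $\chi(\Gamma)\ge\chi(Q)-s=\chi(R')$, so $\operatorname{rk}\Gamma\le\operatorname{rk}R'$. Finitely generated free groups are Hopfian, so $\Gamma\to R'$ is a homotopy equivalence. ∎

## 5. Orbits and word values

**Proof of Theorem A.** Write $h=h(\mathbf w)$.

*Upper bound.* Let $\mathbf v=\phi(\mathbf w)$ with $\|\mathbf v\|\le n$. By Lemmas 4.2 and 4.3, $\mathbf v$ is determined by one of $n^{O(1)}$ unlabelled surjections $\Sigma\to\Gamma$, together with an admissible labelling $f$ of $\Gamma$. By Proposition 3.1, it suffices to show that $c(f)\le hn$.

Take an absorption sequence for $f$. Let $n_i\ge1$ be the number of edges of $\Sigma$ that map to $e_i$. By (a), $\sum n_i\le n$.

Attach to $\Gamma_i$ one loop for each basis letter missing from its labelling. The labelling now identifies its fundamental group with $F$. The graph has no vertex of degree one, so the edge $e_i$ defines a splitting $S_i$ of $F$. The cycles of $\Sigma$ map to cyclically reduced loops, so $\ell_{S_i}(\mathbf v)=n_i$. By (b), the connected subgraph $Z_i$ does not contain $e_i$, so $k_i\le\rho(S_i)$. Since $h(\mathbf v)=h$, we obtain
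$$\log(2k_i-1)\le\log(2\rho(S_i)-1)\le h\,n_i.$$
Summing over $i$ gives $c(f)\le hn$.

*Lower bound.* Let $S$ attain the maximum. After applying an automorphism to $\mathbf w$, we may assume that $A$ is generated by basis letters, and that $t$ is the remaining letter or $A'$ is generated by the remaining letters.

For $g\in A$, let $\phi_g$ be the automorphism that fixes $A$ and sends $t\mapsto tg$, or sends $y\mapsto g^{-1}yg$ for $y\in A'$. Then
$$\|\phi_g(\mathbf w)\|\le\|\mathbf w\|+\ell_S(\mathbf w)\,|g|.$$
So at least a constant times $e^{hn}$ elements $g\in A\cap B_n$ give a tuple of length at most $n$.

Choose $w_j$ with $\ell_S(w_j)>0$. In its cyclic normal form, $\phi_g$ changes only the $A$-syllables. Here we include empty syllables between consecutive letters $t^{\pm1}$. Some syllable $c$ becomes $gc$, or $cg^{-1}$, or $gcg^{-1}$ with $c\ne1$. Hence the conjugacy class $\phi_g(w_j)$ confines $g$ to boundedly many cosets of a cyclic group. Each such coset meets $B_n$ in $O(n)$ elements. Therefore $N_{\mathbf w}(n)$ is at least a constant times $e^{hn}/n$ for large $n$. ∎

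**Proof of Corollary B.** For separating $S$, the number $\ell_S(w)$ is even. For nonseparating $S$, the equality $\ell_S(w)=1$ would make $w$ primitive. Hence $h(w)\le\frac12\log p$.

A conjugacy class of length $l\le n$ has $O(l\,q^{(n-l)/2})$ elements in $B_n$. Therefore
$$|\operatorname{Aut}(F)w\cap B_n|\le O(q^{n/2})\sum_{l\ge1}l\,N_w(l)\,q^{-l/2}.$$
The series converges by Theorem A, because $p<q$. The conjugates of $w$ alone give the lower bound. ∎

**Remark 5.1.** Separating splittings are needed in the formula. Let $w=a_1^s\cdots a_r^s$ with $r,s\ge3$. This word is not primitive, and it has length two in the separating splitting $\langle a_1,\dots,a_{r-1}\rangle*\langle a_r\rangle$. So $e^{h(w)}=\sqrt{2r-3}$.

On the other hand, $\mu(w)=s$. Every cut of the Whitehead graph separating $a_i$ from $a_i^{-1}$ has at least $s$ edges, so $w$ has minimal length in its orbit. By peak reduction [LS, §I.4], any cyclic word in the orbit can be carried to $w$ by Whitehead moves that do not increase length. Each move either permutes and inverts letters, or changes the number of occurrences of only one letter. So every letter occurs at least $s$ times in every word of the orbit.

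**Proof of Theorem E.** Apply Lemma 4.2 to a nontrivial value of $w$. Give the edges of $X$ distinct new letters. By (2), the cycle $\Sigma$ then spells a cyclically reduced value of $w$ in the free group on these letters. So it crosses each edge of $Q$ at least $\nu=\nu(w)$ times, and $Q$ has at most $n/\nu$ edges.

Now choose the labels of $Q$ in the order in which $\Sigma$ first meets its edges. Each edge after the first has at most $q$ possible labels. With (3), this gives the upper bound $n^{O(1)}q^{n/\nu}$.

For the lower bound, take a cyclically reduced value $W(t,y_1,\dots,y_s)$ of $w$ in which $t^{\pm1}$ occurs $\nu$ times. Substitute $y_i\mapsto a_2^ia_1a_2^{-i}$ and $t\mapsto g$, where $g$ is a reduced word of length $l$ that begins and ends with $a_1$. Nontrivial words in the $y_i$ become words beginning with $a_2$ and ending with $a_2^{-1}$. So no letter of a copy of $g^{\pm1}$ cancels.

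The resulting cyclic word has length $\nu l+O(1)$ and contains $g$ or $g^{-1}$. It therefore arises from only $O(l)$ words $g$. There are at least a constant times $q^l$ choices of $g$. Take $l=n/\nu-O(1)$. ∎

## 6. Units

**Proof of Theorem D.** For the lower bound, use the bases
$$(ga_1g^{-1},\ ga_2g^{-1},\ a_3g_3,\ \dots,\ a_rg_r).$$
Here $g\in\langle a_1,a_2\rangle$ has length at most $(n-1)/2$, and $g_j\in\langle a_1,\dots,a_{j-1}\rangle$ has length at most $n-1$. These bases are distinct, and there are at least a constant times $\beta_r^n$ of them.

For the upper bound, view a basis $(u_1,\dots,u_r)\in B_n^r$ as an admissible labelling $f$ of a wedge $\Gamma$ of $r$ cycles, which we call *petals*. There are at most $n^r$ choices of $\Gamma$. By Proposition 3.1, it suffices to prove $c(f)\le n\log\beta_r$.

*Claim.* Let $\Delta$ be obtained from $\Gamma$ by folds, and let $Z\subset\Delta$ be connected of rank at least $k$. Then there is a set $J$ of $r-k$ petals with the following property. Every edge outside $Z$ is either crossed by a petal in $J$, or crossed at least twice by every petal not in $J$.

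To prove this, let $k'=\operatorname{rk}Z$. The petals form a basis of $H_1(\Delta;\mathbb Q)$. Choose a set $J'$ of $r-k'$ petals that spans modulo $H_1(Z;\mathbb Q)$. Suppose an edge $e$ lies neither in $Z$ nor on a petal of $J'$. All homology is then carried by the complement of $e$, so $e$ separates.

Let $Y$ be the side of $e$ not containing the base vertex. It has positive rank, by admissibility. The projection onto $H_1(Y;\mathbb Q)$ kills $J'$, so it does not kill $H_1(Z;\mathbb Q)$. Hence $Z\subset Y$ and $\operatorname{rk}Y\ge k'$. All $k'$ remaining petals must therefore enter $Y$, and each crosses $e$ at least twice. Any $J\supset J'$ of size $r-k$ proves the claim.

Now take an absorption sequence, and put $I_k=\{i:k_i\ge k\}$ for $2\le k\le r$. Apply the claim to $Z_i\subset\Gamma_i$ for the least $i\in I_k$. By (b), we obtain a set $J_k$ of $r-k$ petals such that, for every $i\in I_k$, one of the following holds:

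* $E_i$ contains an edge of a petal in $J_k$;
* $E_i$ contains at least two edges of every petal not in $J_k$.

If $I_k$ is empty, choose $J_k$ arbitrarily. Let $s_k$ be the number of $i\in I_k$ for which the first alternative fails, and put $s_{r+1}=0$. By (a), $s_2\le n/2$.

For $k<r$, some petal belongs to $J_k$ but not to $J_{k+1}$. Each of the sets $E_i$ counted by $s_{k+1}$ contains at least two edges of this petal. Counting the edges of the petals in $J_k$, and using (a), gives
$$(|I_k|-s_k)+s_{k+1}\le(r-k)n.$$
This also holds for $k=r$, where both sides are zero.

Put $c_k=\log\frac{2k-1}{2k-3}$, which decreases in $k$. The cost of the sequence is
$$\begin{aligned}\sum_{k=2}^r c_k|I_k|&\le n\sum_{k=2}^r(r-k)c_k+c_2s_2+\sum_{k=3}^r(c_k-c_{k-1})s_k\\&\le n\sum_{j=1}^{r-1}\log(2j-1)+\frac n2\log3=n\log\beta_r.\qquad∎\end{aligned}$$

## 7. Primes

We adapt to tuples a double-covering argument that Puder [Pu2, §4] used for single words.

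Let $\varphi(a_i)=u_i$. Then $\varphi$ is non-prime if and only if the following holds.

$(*)$ *The $u_i$ lie in a proper subgroup $K<F$ of rank at most $r$, and do not form a basis of $K$.*

Indeed, if $\varphi$ is not injective, take $K=\varphi(F)$, which has rank less than $r$. Suppose $\varphi$ is injective. If $\varphi=\alpha\beta$ with neither factor an automorphism, take $K=\alpha(F)$. This is proper by the Hopf property. If the $u_i$ were a basis of $K$, then $\alpha$ would be injective and $\beta$ onto, a contradiction. Conversely, given $K$, choose $\alpha$ with image $K$ and lift $\varphi$ to $\beta$ with $\varphi=\alpha\beta$. Neither $\alpha$ nor $\beta$ is onto.

Say that a tuple of elements of $K$ *doubly covers* $K$ if its reduced loops cross every edge of the Stallings graph of $K$ at least twice in total. We count $1$ as a proper power.

**Lemma 7.1.** *Suppose $\varphi$ is not prime. Then either some $u_i$ is a proper power, or, for some $k\ge2$, some $k$ of the $u_i$ doubly cover a nontrivial proper subgroup of rank at most $k$.*

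**Proof.** Call a nonempty set $I$ of indices *bad* if $(u_i)_{i\in I}$ lies in a proper subgroup $K$ of rank at most $|I|$ without being a basis of it. By $(*)$, a bad set exists. Choose a minimal one, and choose $K$ of least rank for it.

If $|I|=1$, the element is a proper power. Otherwise $K\ne1$, by minimality of $I$. The loops cross every edge of the Stallings graph, since a proper connected based subgraph has smaller rank.

Suppose an edge is crossed exactly once in total, by $u_i$. This edge does not separate. Deleting it gives a subgroup $K'$ with $K=K'*\langle u_i\rangle$. The remaining elements lie in $K'$ and do not form a basis of it. So $I\setminus\{i\}$ is bad, a contradiction. ∎

Call a subgroup *standard* if it is conjugate to one generated by basis letters. For $k\ge2$, let $\lambda_k$ be the positive solution of
$$\frac{2(k-1)}{\lambda+1}+\frac2{\lambda^2+1}=1.\tag{2}$$
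The left side is decreasing, and substitution gives $\max(2,2k-3)<\lambda_k<2k-1$.

**Lemma 7.2.** *Let $2\le k\le r$. The number of tuples in $B_n^k$ that doubly cover some nontrivial subgroup of rank at most $k$, other than a standard subgroup of rank $k$, is at most $\max(\sqrt q,\lambda_k)^{kn+o(n)}$.*

**Proof.** The Stallings graph has $V\le kn/2$ edges. By (G1), it has $n^{O(1)}$ possible shapes. Each shape has $O(q^V)$ immersed labellings.

Fix the labelled graph. Contract its stem. Shrink each topological edge of the core to length one, with one exception: if the core is a subdivided rose with $k$ petals, keep one petal of length two. This is possible because the subgroup is not standard. We obtain one of finitely many based graphs $Y$.

We have contracted a forest, so distinct reduced loops map to distinct reduced loops. Each contracted edge was crossed at least twice. The tuple therefore becomes a tuple of loops in $Y$ of total length at most $kn-2V+O(1)$.

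We claim that reduced loops in $Y$ have growth rate at most $\lambda_k$. This is clear if all degrees are at most $2k-2$. Otherwise the degree formula shows that $Y$ is a wedge of one of three kinds:

* $k-1$ loops and a cycle of length two;
* $k-1$ loops and a lollipop, that is, an edge ending in a loop;
* $k-2$ loops and a theta graph.

For a based graph, let $G(z)$ be the generating series of reduced loops, and put $H=1-1/G$. By the growth formula for free products, $H$ is additive under wedges. The series of a wedge converges at $z>0$ if the series of the pieces converge and their values of $H$ sum to less than one. For the loop, the two-cycle, the lollipop and the theta graph, respectively,
$$H_1=\frac{2z}{1+z},\quad H_2=\frac{2z^2}{1+z^2},\quad H_3=\frac{2z^3}{1-z+2z^3},\quad H_4=\frac{6z^2}{1+2z^2}.$$
For $0<z<1/2$, the four series $G$ converge, $H_3\le H_2$, and $H_4\le H_1+H_2$. So in all three cases $H\le(k-1)H_1+H_2$. By (2), this is less than one for $z<1/\lambda_k$. The growth rate does not depend on the base vertex, so the claim follows.

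The number of tuples is thus at most $e^{o(n)}\sum_{V\le kn/2}q^V\lambda_k^{kn-2V}$, which gives the stated bound. ∎

**Proof of Theorem C.** Choose $u_1,\dots,u_r$ independently and uniformly in $B_n$. Note that $|B_n|\sim\frac r{r-1}q^n$. We use the fact that primitive elements have density zero in a free group of rank at least two [PW]. Put
$$\theta_k=\Bigl(\frac{2k-1}{q}\Bigr)^k,\qquad\Theta=\max(q^{-1/2},\theta_{r-1}).$$
Call an event *negligible* if its probability is $O((\Theta-\varepsilon)^n)$ for some $\varepsilon>0$.

*Step 1: comparison of rates.* For $r=2,3,4,5$, the number $1/\theta_{r-1}$ equals $3$, $25/9$, $343/125$, $6561/2401$. For $r\ge6$, it is $(1+2/p)^{(p+1)/2}\le e^{10/9}<\sqrt q$. Hence
$$\theta_{r-1}<q^{-1/2}\ \text{ for } r\le4,\qquad \theta_{r-1}>q^{-1/2}\ \text{ for } r\ge5.$$
The function $k\mapsto\log\theta_k$ is strictly convex on $[1,\infty)$, and $\theta_1=1/q$. So $\theta_k<\Theta$ for $k\le r-2$.

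Next, $(\lambda_k/q)^k<\Theta$ for $2\le k\le r$. For $k<r$ this follows from $\lambda_k<2k-1$. For $k=r\le4$ it follows from the bounds $\lambda_2<2.14$, $\lambda_3<3.7$ and $\lambda_4<5.45$. For $k=r\ge5$ we have $p\ge7$, and (2) gives
$$\lambda_r-p=\frac{2(\lambda_r+1)}{\lambda_r^2+1}<\frac2{p-1}.$$
Therefore
$$r\log\frac{\lambda_r}{p}<\frac{p+3}{p(p-1)}<\frac2{p+1}<\log\frac qp,$$
which says that $(\lambda_r/q)^r<\theta_{r-1}$. Also $q^{-k/2}<\Theta$ for $k\ge2$. All the events counted in Lemma 7.2 are thus negligible.

*Step 2: standard subgroups.* Let $2\le k\le r-1$. A standard subgroup of rank $k$ is uniquely of the form $gAg^{-1}$, where $A$ is generated by $k$ basis letters and $g$ does not end in a letter of $A$. For $1\ne x\in A$ we have $|gxg^{-1}|=|x|+2|g|$. So the probability that $k$ given $u_i$ are nontrivial and lie in a common standard subgroup of rank $k$ is
$$O\Bigl(q^{-kn}\sum_{j\le n/2}q^j(2k-1)^{k(n-2j)}\Bigr)=O\bigl(n(\theta_k^n+q^{-n})\bigr).\tag{3}$$
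This is negligible unless $k=r-1$ and $r\ge5$.

*Step 3: proper powers.* There are $q^l+O(1)$ cyclically reduced words $c$ of length $l\ge1$. For each, exactly $q^j$ words $g$ of length at most $j$ make $gcg^{-1}$ reduced. The number of nontrivial $s$-th powers in $B_n$ is therefore
$$\sum_{1\le l\le n/s}(q^l+O(1))\,q^{\lfloor(n-sl)/2\rfloor}.$$
For $s=2$ this is $(n/2+O(1))q^{\lfloor n/2\rfloor}$. Its sum over all $s\ge3$ is $O(q^{n/2})$. Hence
$$\Pr(\text{some }u_i\text{ is a proper power})\sim\frac{r-1}2\,n\,q^{-\lceil n/2\rceil},\tag{4}$$
and squares give the main term.

*Step 4: the case $r\le4$.* By Lemma 7.1 and Steps 1 and 2, outside a negligible event every non-prime tuple contains a proper power.

Conversely, suppose $u_1=x^s$ with $s\ge2$. Then $K=\langle x,u_2,\dots,u_r\rangle$ satisfies $(*)$ unless $K=F$. In that case $u_2$ is primitive. This event has probability $o(1)$ and is independent of $u_1$. The same argument applies to each index, so $P_r(n)$ has the asymptotics (4).

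*Step 5: the case $r\ge5$.* Proper powers are now negligible. Let $M$ be the number of pairs $(i,K)$ such that $K$ is standard of rank $r-1$ and $u_j\in K\setminus\{1\}$ for all $j\ne i$. By Lemma 7.1 and Steps 1 and 2, outside a negligible event every non-prime tuple has $M\ge1$.

Let $A=\langle a_1,\dots,a_{r-1}\rangle$, so that $|A\cap B_n|\sim\frac{r-1}{r-2}p^n$. The number of words of length $j$ not ending in a letter of $A$ is $b_0=1$ for $j=0$, and $b_j=2q^{j-1}$ for $j\ge1$. By dominated convergence, which applies since $q<p^{2r-2}$,
$$\mathbb EM=r^2\sum_{j\le n/2}b_j\left(\frac{|A\cap B_{n-2j}|-1}{|B_n|}\right)^{r-1}\sim C_r\,\theta_{r-1}^n.\tag{5}$$

We next show that multiple pairs are rare. Write a nontrivial element as a reduced word $gcg^{-1}$, with $c$ cyclically reduced. The standard subgroups containing it are the groups $gA'g^{-1}$, where $A'$ is generated by basis letters and contains $c$. Hence $M\le r^2$. It also follows that two distinct standard subgroups of rank $r-1$ intersect trivially or in a standard subgroup of rank $r-2$.

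So if $M\ge2$, one of two things happens. Either all $r$ elements are nontrivial and lie in one standard subgroup of rank $r-1$. Summing as in (5), this has probability $O((p/q)^{rn})$. Or $r-2$ of them are nontrivial and lie in a standard subgroup of rank $r-2$, which is covered by (3). Both events are negligible. Thus $\Pr(M\ge1)\sim\mathbb EM$.

Finally, suppose $(r,K)$ is counted by $M$, and put $K^+=\langle K,u_r\rangle$. This subgroup satisfies $(*)$ unless one of the following holds.

* $K^+=F$. Then $u_r$ is primitive in $F$.
* The $u_i$ form a basis of $K^+$. Then $K^+=K*\langle u_r\rangle$, and killing $u_r$ shows that $u_1,\dots,u_{r-1}$ is a basis of $K$. So $u_1$ is primitive in $K$.

For each fixed $K$, these conditions hold for a proportion $o(1)$ of the tuples counted. The same is true for the other indices $i$. By dominated convergence, they contribute $o(\theta_{r-1}^n)$ to (5). Therefore $P_r(n)\sim C_r\theta_{r-1}^n$. ∎
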